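\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{The mass decides: blow-up and large time behaviour for the\\ critical Patlak-Keller-Segel model with degenerate diffusion}
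\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the parabolic-elliptic Patlak-Keller-Segel system in dimension $d\ge3$ with the critical porous medium exponent $m=2-2/d$, for arbitrary non-negative, bounded and integrable initial data. We prove that every solution whose mass exceeds the critical mass $M_c$ blows up in finite time, with no assumption on symmetry, free energy or moments. We also determine the large time behaviour of all the other solutions. Below $M_c$ they approach the self-similar solution. At $M_c$ they converge to a stationary state if and only if the moment of order $d$ of the initial condition is finite. Otherwise they spread along the family of stationary states, at a rate which we compute exactly.
\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{pks}
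\partial_t u=\dv\left[\nabla u^m-u\,\nabla(\K*u)\right]\quad\text{for } t>0,\ x\in\R^d,\qquad u(0)=u_0,
\end{equation}
a model for chemotaxis and for self-gravitating particles. Here
\[
d\ge3,\qquad m:=\frac{2(d-1)}{d},\qquad \K(x):=\frac{c_d}{|x|^{d-2}},\qquad c_d:=\frac1{(d-2)\sigma_d},
\]
and $\sigma_d$ is the area of the unit sphere. Our only hypothesis on the initial condition is
\begin{equation}\label{data}
u_0\in L^1(\R^d)\cap L^\infty(\R^d),\qquad u_0\ge0,\qquad M:=\|u_0\|_1>0.
\end{equation}
The mass $M$ is conserved. For this value of $m$ it is also unchanged by the scaling $u\mapsto\lambda^du(\lambda^dt,\lambda x)$ of the equation. The {\it free energy}, the {\it flux} and the {\it dissipation} of a density $u$ are
\begin{gather*}
\F[u]:=\frac{\|u\|_m^m}{m-1}-\frac{c_d}2\,\W(u),\qquad \W(u):=\iint\frac{u(x)\,u(y)}{|x-y|^{d-2}}\dd x\dd y,\\
J[u]:=u\,\nabla(\K*u)-\nabla u^m,\qquad \D[u]:=\int_{\{u>0\}}\frac{|J[u]|^2}{u}\dd x .
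\end{gather*}
We write $M_2[u]:=\int|x|^2u\dd x$ and $B_r:=B(0,r)$.

\begin{definition}[Solution]
A solution on $[0,T)$ is a non-negative function $u\in C([0,T);L^1(\R^d))$ with $u(0)=u_0$ which solves \eqref{pks} in the sense of distributions and satisfies $u\in L^\infty((0,t)\times\R^d)$ and $u^m\in L^2(0,t;H^1(\R^d))$ for all $t<T$.
\end{definition}

There is a unique maximal solution, see Section~\ref{sec:reg}. Its existence time is denoted by $T_\omega$.

The critical mass was identified by Blanchet, Carrillo and Lauren\c{c}ot \cite{BCL}. If $C_*$ is the best constant in
\begin{equation}\label{vhls}
\W(|h|)\le C_*\,\|h\|_1^{2/d}\,\|h\|_m^m,
\end{equation}
then $M_c:=[2/((m-1)C_*c_d)]^{d/2}$, so that
\begin{equation}\label{coer}
\F[u]\ge\frac{C_*c_d}{2}\left(M_c^{2/d}-\|u\|_1^{2/d}\right)\|u\|_m^m .
\end{equation}
We shall use three further results of \cite{BCL}, quoted with the numbering of the arXiv version.
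\begin{itemize}
\item[(F1)] (Propositions 3.4 and 3.5.) Let $\zeta$ be the positive radial solution to $\Delta\zeta+\frac{m-1}m\zeta^{1/(m-1)}=0$ in $B_1$ which vanishes on $\partial B_1$, and let $V:=\zeta^{1/(m-1)}$, extended by zero. Then $\|V\|_1=M_c$ and $\F[V]=0$. With $\phi_V:=\K*V$ we have $\frac m{m-1}V^{m-1}=(\phi_V-c_dM_c)_+$. In particular $V$ is a stationary solution.
\item[(F2)] (Steps 1 and 2 of the proof of Proposition 4.4.) If $v_k\ge0$, $\|v_k\|_1=M_c$, $\|v_k\|_m=\|V\|_m$ and $\F[v_k]\to0$, then a sub-sequence converges to $V$ in $L^1\cap L^m$, up to translations.
\item[(F3)] (Theorem 5.2 and Corollary 5.7.) For $M<M_c$ there is a continuous, compactly supported, radially non-increasing function $W_M$ of mass $M$ with $J[W_M]=y\,W_M$. It is the profile of a self-similar solution.
\end{itemize}

For data with a finite second moment and $\nabla u_0^m\in L^2$, the main theorem of \cite{BCL} states that solutions are global if $M\le M_c$, and that for each $M>M_c$ {\it some} solutions blow up, namely those with negative free energy. Three questions are left open there. Can a solution with $M>M_c$ be global? How do solutions with $M=M_c$ behave, and does their second moment stay bounded? Does the self-similar solution attract all solutions with $M<M_c$?

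The later answers rest on a comparison principle for radial solutions. Bedrossian and Kim \cite{BK} proved that all radial solutions with $M>M_c$ blow up. Yao \cite{Yao} proved that radial compactly supported solutions converge to a stationary state if $M=M_c$, and to the self-similar solution if $M<M_c$. Without symmetry, convergence to self-similarity was obtained for small masses \cite{Bed,Yao}. Symmetrisation \cite{KY,Yao} bounds the concentration of a general solution from above by that of a radial one. This yields upper bounds, but it cannot force blow-up. The survey \cite{CCY} lists the non-radial problem as open both for $M>M_c$ and for $M=M_c$, and we know of no later solution. Global existence and $L^\infty$-bounds under weaker assumptions on the data are studied in \cite{EJS,LM}. For the classical system, $d=2$ and $m=1$, the second moment is an affine function of time, which gives blow-up above $8\pi$ at once. Wei \cite{Wei} removed the moment assumption in that case, and the dynamics at mass $8\pi$ is studied by Buseghin and Collot in \cite{BC}.

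We answer the three questions for all data satisfying \eqref{data}. Set
\[
\kappa:=\frac{d\,M_c}{\sigma_d},\qquad \I(t):=\int_{\R^d}\min\{|x|^d,\kappa t\}\,u_0(x)\dd x .
\]

\begin{theorem}[Trichotomy]\label{main}
Let $u$ be the maximal solution with an initial condition satisfying \eqref{data}. Then $T_\omega=\infty$ if and only if $M\le M_c$. More precisely, the following holds, the limits being taken in $L^1(\R^d)\cap L^\infty(\R^d)$ as $t\to\infty$.
\begin{itemize}
\item Sub-critical case: if $M<M_c$, then $\|u(t)\|_\infty\le C(d,M)/t$ and
\[
(1+dt)\,u\big(t,(1+dt)^{1/d}\,\cdot\,\big)\longrightarrow W_M .
\]
\item Critical case: let $M=M_c$.
\begin{itemize}
\item[(a)] If $\int|x|^du_0\dd x<\infty$, then $M_2[u(t)]$ is bounded and there is $\lambda_\infty>0$ such that
\[
u(t)\longrightarrow\frac1{\lambda_\infty^{d}}\,V\Big(\frac{\cdot-\bar x}{\lambda_\infty}\Big),\qquad \bar x:=\frac1{M_c}\int x\,u_0\dd x .
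\]
\item[(b)] If $\int|x|^du_0\dd x=\infty$, then
\[
\ell(t)^d\,u\big(t,\ell(t)\,\cdot\,\big)\longrightarrow V,\qquad \ell(t):=\Big(\frac{\I(t)}{M_2[V]}\Big)^{1/d}\longrightarrow\infty .
\]
\end{itemize}
\item Super-critical case: if $M>M_c$, then $T_\omega<\infty$ and $\limsup_{t\nearrow T_\omega}\|u(t)\|_m=\infty$.
\end{itemize}
\end{theorem}

Case (b) does occur under the assumptions of \cite{BCL}. If $u_0$ behaves like $|x|^{-d-\beta}$ at infinity with $2<\beta<d$, its second moment is finite. The theorem shows that $\|u(t)\|_\infty$ is then of order $t^{-(d-\beta)/d}$ and that $M_2[u(t)]\to\infty$. Several of our arguments use compactness, so that we obtain no explicit bound on the blow-up time and no rate of convergence to the profiles.

The proof has three ingredients. The first is an inequality of \L ojasiewicz type,
\[
|\F[u]|\le C\,\|J[u]\|_1^{(d-2)/(d-1)},
\]
valid for every mass. It replaces the second moment and confines any global solution to the scale $t^{1/d}$. The second is a classification of the limits of almost stationary sequences in self-similar variables, allowing for concentration. Here we use an infinitesimal form of the continuous Steiner symmetrisation \cite{Brock}, which Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} applied to the symmetry of stationary states. The third, needed only for $M=M_c$, is a modulation analysis in the spirit of \cite{Wein}. It shows that the $d$-th power of the radius of the core grows at a rate proportional to the mass outside the core, and that in the variable $|x|^d$ this outer mass falls inwards at speed $\kappa$.

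Section~\ref{sec:reg} collects local regularity estimates. Section~\ref{sec:energy} contains the results on $\F$ and $\D$ which do not involve time. Section~\ref{sec:threshold} treats the super-critical and critical cases, and Section~\ref{sec:sub} the sub-critical one.

\section{Regularity criteria}\label{sec:reg}

Unless stated otherwise, constants depend only on $d$ and on an upper bound for the mass. We fix a smooth non-increasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and we put
\[
\X:=\{u\in L^1\cap L^\infty:\ u\ge0,\ \nabla u^m\in L^1\},\qquad \alpha:=\frac{d-2}{d(d-1)} .
\]
Note that $\|J[u]\|_1^2\le\|u\|_1\D[u]$. Under $u\mapsto\lambda^du(\lambda\,\cdot)$, the quantities $\F$, $\|J\|_1$ and $\D$ are multiplied by $\lambda^{d-2}$, $\lambda^{d-1}$ and $\lambda^{2d-2}$. The Hardy-Littlewood-Sobolev (HLS), H\"older and Sobolev inequalities give
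\begin{gather}
\iint\frac{|h(x)\,h(y)|}{|x-y|^{d-1}}\dd x\dd y\le C\|h\|_{2d/(d+1)}^2\le C\|h\|_1^{2/d}\|h\|_2^m,\label{hls2}\\
\|h\|_m^m\le\|h\|_1^{2/d}\|h\|_2^{2(d-2)/d}\le\|h\|_1^\alpha\big(\|h\|_1+\|h\|_2^m\big),\label{holder}\\
\|w\|_{d/(d-1)}\le C\|\nabla w\|_1,\qquad \big\||h|^m\big\|_{d/(d-1)}=\|h\|_2^m.\label{sob}
\end{gather}

Two facts are taken from the literature.
\begin{itemize}
\item[(F4)] \cite{BRB} Under \eqref{data} there is a unique maximal solution. It conserves mass, and it is unbounded on $(0,T_\omega)\times\R^d$ if $T_\omega<\infty$.
\item[(F5)] \cite{DiB,KZ} Let $u$ be a weak solution to $\partial_tu=\dv(\nabla u^m-ub)$ in $(-1,0]\times B_1$ with $0\le u\le K$ and $|b|\le K$. Then $u$ has in $[-1/2,0]\times B_{1/2}$ a modulus of continuity depending only on $d$ and $K$.
\end{itemize}

\begin{lemma}[Energy identity]
For a solution $u$, the function $t\mapsto\F[u(t)]$ is locally absolutely continuous and
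\begin{equation}\label{energy}
\frac{\rm d}{{\rm d}t}\F[u(t)]=-\D[u(t)] .
\end{equation}
In particular $u(t)\in\X$ for a.e.\ $t$, and $\frac{\rm d}{{\rm d}t}\int\psi u=\int\nabla\psi\cdot J[u]$ for bounded Lipschitz functions $\psi$.
\end{lemma}

\begin{proof}
On compact time intervals, $J=J[u]$ and $\nabla\K*u$ are square integrable, and $\partial_tu=-\dv J$. By the usual chain rule \cite{AL} we may test the equation with $\K*u$ and with $\frac m{m-1}(u^{m-1}-\eta^{m-1})_+$, which is a Lipschitz function of $u^m$. The second choice produces the integral over $\{u>\eta\}$ of $\nabla u^m\cdot\nabla\K*u-|\nabla u^m|^2/u$. We let $\eta\to0$ by dominated and monotone convergence, and subtract the identity given by the first choice.
\end{proof}

The next two lemmas express that concentration requires a definite amount of mass. For earlier $\eps$-regularity results on degenerate Keller-Segel systems see \cite{Sug}.

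\begin{lemma}[Local bounds by the flux]\label{lem:static}
There is $\eps_0=\eps_0(d)>0$ such that, if $u\in\X$ and $\eps:=\int_{B(x,2r)}u\le\eps_0$, then
\begin{align}
\|u\|_{L^2(B(x,r))}^m+\int_{B(x,r)}|\nabla u^m|&\le C\Big(r^{1-d}\eps+\int_{B(x,2r)}|J[u]|\Big),\label{st1}\\
\int_{B(x,r)}u^m&\le C\eps^\alpha\Big(r^{2-d}\eps+r\int_{B(x,2r)}|J[u]|\Big).\label{st2}
\end{align}
\end{lemma}

\begin{proof}
By scaling we take $x=0$ and $r=1$. Let $\vartheta:=\chi(|\cdot|)$ and $g:=\vartheta^du$, so that $g^m=\vartheta^{2d-2}u^m$. Then
\[
\|\nabla g^m\|_1\le\int_{B_2}|J[u]|+\int\vartheta^{2d-2}u\,|\nabla\K*u|+C\int\vartheta^{2d-4}u^m .
\]
We have $\vartheta(x)^{d-1}\le C\vartheta(y)^{d-1}+C|x-y|^{d-1}$ and $\vartheta^{d-1}u=u^{1/d}g^{(d-1)/d}$. By the HLS and H\"older inequalities, the second integral is therefore at most
\[
C\|\vartheta^{d-1}u\|_{2d/(d+1)}^2+C\eps\|u\|_1\le C\eps^{2/d}\|g\|_2^m+C\eps\|u\|_1 .
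\]
The third one equals $\int u^{2/d}g^{2(d-2)/d}$, which is at most $\eps^\alpha(\eps+\|g\|_2^m)$ as in \eqref{holder}. Since $\|g\|_2^m\le C\|\nabla g^m\|_1$, the terms containing $\|g\|_2^m$ are absorbed for small $\eps_0$. This proves \eqref{st1}, and \eqref{st2} follows by \eqref{holder}.
\end{proof}

\begin{lemma}[From small mass to pointwise bounds]\label{lem:parab}
For $\delta\in(0,1]$ there is $\eta=\eta(d,M,\delta)>0$ with the following property. If $0<r^d\le t_0<T_\omega$ and $\int_{B(x_0,r)}u(t)\le\eta$ for all $t\in[t_0-r^d,t_0]$, then $u(t_0,x_0)\le\delta r^{-d}$.
\end{lemma}

\begin{proof}
By (F5), $u$ is continuous for $t>0$. We scale to $r=1$ and use a standard point selection. Put $Q_\varrho:=[t_0-\varrho^d,t_0]\times\bar B(x_0,\varrho)$ and
\[
K:=\sup_{0\le\varrho<1}(1-\varrho)^d\max_{Q_\varrho}u<\infty .
\]
Assume that $u(t_0,x_0)>\delta$, so that $K>\delta$. Choose $\varrho<1$ and $(t_1,x_1)\in Q_\varrho$ with $(1-\varrho)^du(t_1,x_1)\ge K/2$, and let $l:=\frac{1-\varrho}2\min\{1,K^{-1/d}\}$. The cylinder $(t_1-l^d,t_1]\times B(x_1,l)$ lies in $Q_{(1+\varrho)/2}$. Hence $v(t,x):=l^du(t_1+l^dt,x_1+lx)$ satisfies $v\le1$ in $(-1,0]\times B_1$ and $v(0,0)\ge2^{-d-1}\delta$. Moreover $|\nabla\K*v|\le C$ in $(-1,0]\times B_{1/2}$. By (F5) we get $\int_{B_1}v(0,\cdot)\ge c(d,M,\delta)>0$, which is impossible for small $\eta$.
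\end{proof}

\begin{corollary}[Existence criterion]\label{cor:crit}
Assume that $0<\lambda^d\le t_0<T_\omega$ and that $\lambda^{d-2}\|u(t)\|_m^m\le K$ on $[t_0-\lambda^d,t_0]$. Then $\lambda^du(t_0,\lambda\,\cdot)$ has a bound and a modulus of continuity on $\R^d$ which depend only on $d$, $M$ and $K$. In particular, $\|u(t)\|_m$ is unbounded on $[0,T_\omega)$ if $T_\omega<\infty$.
\end{corollary}

\begin{proof}
Scale to $\lambda=1$. By the H\"older inequality, small balls carry uniformly small mass. Lemma~\ref{lem:parab} then bounds $u$ on $[t_0-1/2,t_0]\times\R^d$, and (F5) gives the modulus of continuity. The last assertion follows from (F4).
\end{proof}

\section{The free energy functional and its dissipation}\label{sec:energy}

\subsection{A gradient inequality}

Let $u\in\X$ and let $X$ be a bounded Lipschitz vector field. Integrating by parts and symmetrising, we find
\begin{equation}\label{virial}
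\int X\cdot J[u]=\int u^m\dv X-\frac1{2\sigma_d}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^d}\,u(x)\,u(y)\dd x\dd y .
\end{equation}
The right-hand side is defined for every Lipschitz field, and it equals $(d-2)\F[u]$ for $X(x)=x$.

\begin{lemma}[Localised virial identity]\label{lem:virial}
Let $u\in\X$, let $G\subset\R^d$ be measurable, and let $r,R>0$. Assume that $\int_{B(x,2r)}u\le\eps\le\eps_0$ for all $x\in G$. Let $X$ be a bounded Lipschitz field with $DX={\rm Id}$ on $B(x,R)$ for all $x\notin G$. Then
\[
\Big|(d-2)\F[u]-\int X\cdot J[u]\Big|\le C\,(1+\|DX\|_\infty)\Big[\eps^\alpha\big(r^{2-d}+r\|J[u]\|_1\big)+R^{2-d}\Big].
\]
\end{lemma}

\begin{proof}
The difference is the right-hand side of \eqref{virial} for the field $Y=x-X$. We have $\dv Y=0$ a.e.\ outside $G$, and $Y(x)=Y(y)$ if $|x-y|<R$ and one of the two points lies outside $G$. By \eqref{vhls} applied to $u\mathbf 1_G$, the difference is at most $C\|DY\|_\infty(\int_Gu^m+R^{2-d})$. Cover $G$ by balls of radius $r$, centred in $G$, whose doubles have bounded overlap, and add up the inequalities \eqref{st2}.
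\end{proof}

\begin{proposition}[\L ojasiewicz inequality]\label{prop:loj}
For all $u\in\X$,
\[
|\F[u]|\le C\,\|J[u]\|_1^{(d-2)/(d-1)} .
\]
\end{proposition}

\begin{proof}
Fix $r>0$ and let $G:=\{x:\int_{B(x,2r)}u\le\eps_0\}$. A maximal family of disjoint balls $B(x_j,2r)$ with $x_j\notin G$ has $n\le\|u\|_1/\eps_0$ members. The union of the balls $B(x_j,5r)$ contains $B(x,r)$ for every $x\notin G$. Let $Z_i\subset\R$ be the projection of this union on the $i$-th axis, and define $X_i(x):=|Z_i\cap(-\infty,x_i)|$. The field $X$ is $1$-Lipschitz, $|X|\le Cnr$, and $DX={\rm Id}$ on the union. Lemma~\ref{lem:virial} with $R=r$ gives $|\F[u]|\le C(r\|J[u]\|_1+r^{2-d})$. It remains to optimise in $r$.
\end{proof}

\subsection{Almost stationary sequences}

For $A>0$ we truncate the confining potential of the self-similar variables by setting
\[
U_A(y):=\int_0^{|y|}\chi(r/A)\,r\dd r,\qquad X_A(y):=\nabla U_A(y)=\chi(|y|/A)\,y .
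\]
Both are bounded, and $|X_A|^2\le2U_A$.

\begin{lemma}[Identification of the limits]\label{lem:limits}
Let $(u_k)$ be a sequence in $\X$ with bounded masses which converges vaguely to a measure $\mu\ne0$. Let $\Psi_k\in C^1(\R^d)$ be Lipschitz and a non-decreasing function of the distance to some point $b_k$. Assume that
\[
f_k:=J[u_k]-u_k\nabla\Psi_k\longrightarrow0\quad\text{in }L^1(\R^d).
\]
\begin{itemize}
\item[(i)] If $\nabla\Psi_k\to0$ locally uniformly, then $\mu$ is a Dirac mass or $\mu=\lambda^{-d}V((\cdot-z)/\lambda)$ for some $\lambda>0$ and $z\in\R^d$.
\item[(ii)] If $\Psi_k=U_{A_k}$ with $A_k\to\infty$, then $\mu$ is a Dirac mass at the origin or $\mu=W_{M'}$ for some $M'<M_c$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{Step 1 - Level segments.} We drop the index $k$ in this step and write $x=(x_1,x')$ and $\phi=\K*u$. For a.e.\ $x'$ the function $u^m(\cdot,x')$ belongs to $W^{1,1}(\R)$. For $h>0$ the set $\{u(\cdot,x')>h\}$ is then a disjoint union of bounded open intervals $I$, which we regard as segments of $\R^d$. Define a measure $\nu$ on segments by
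\[
\int g\dd\nu:=\int_{\R^{d-1}}\int_0^\infty\sum_Ig(I)\dd h\dd x',\qquad\text{so that}\qquad\int\psi\,u\dd x=\int\Big(\int_I\psi\Big)\dd\nu(I).
\]
Let $c(I)$ be the first coordinate of the midpoint of $I$. On $I$ we have $f/u=\nabla(\phi-\Psi-\frac m{m-1}u^{m-1})$ in the direction $x_1$, and $u$ takes the same value at both ends. Hence
\begin{equation}\label{segment}
\int_I\partial_1\Psi+\int k(I,I')\dd\nu(I')=-\int_I\frac{f_1}u,\qquad k(I,I'):=\frac1{\sigma_d}\int_I\int_{I'}\frac{x_1-y_1}{|x-y|^d}.
\end{equation}
The kernel $k$ is antisymmetric, and it is $\nu\otimes\nu$-integrable by \eqref{hls2}.

Suppose that $\delta:=c(I)-c(I')\ge0$ and that the two lines are at distance $\xi>0$. Let $\omega$ be the convolution of the indicator functions of the two centred intervals. It is even and non-increasing in $|s|$, and
\[
\sigma_d\,k(I,I')=\int_0^\infty\frac{s}{(s^2+\xi^2)^{d/2}}\,\big[\omega(s-\delta)-\omega(s+\delta)\big]\dd s\ge0 .
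\]
If $I$ and $I'$ lie in $B_L$, then $s^2+\xi^2\le4L^2$ wherever the bracket is non-zero, and thus
\begin{equation}\label{klower}
\sigma_d\,k(I,I')\ge(2L)^{-d}\,\big(c(I)-c(I')\big)\,|I|\,|I'| .
\end{equation}

The sign of $\int_I\partial_1\Psi$ is that of $c(I)-b_1$. Given $\tau\in\R$, integrate \eqref{segment} over $\{c>\tau\}$ if $\tau\ge b_1$, and over $\{c\le\tau\}$ otherwise. In both cases the two terms on the left-hand side have the same sign, and antisymmetry gives
\[
\iint_{c(I)>\tau\ge c(I')}k(I,I')\dd\nu\dd\nu\le\|f\|_1 .
\]
Let $\nu^L$ be the restriction of $\nu$ to the segments contained in $B_L$. We integrate over $\tau\in(-L,L)$ and use \eqref{klower} to obtain
\begin{equation}\label{variance}
\iint\big(c(I)-c(I')\big)^2\,|I|\,|I'|\dd\nu^L\dd\nu^L\le CL^{d+1}\|f\|_1 .
\end{equation}
In case (ii), with $L\le A_k$, we have $\int_I\partial_1\Psi=c(I)|I|$ for $I\subset B_L$. Integrating \eqref{segment} over $\{c>0\}$ and over $\{c<0\}$, we then also get
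\begin{equation}\label{centre}
\int|c(I)|\,|I|\dd\nu^L\le2\|f\|_1 .
\end{equation}

\step{Step 2 - Symmetry.} Choose $L_k\to\infty$ with $L_k^{d+1}\|f_k\|_1\to0$, and with $L_k\le A_k$ in case (ii). A segment which meets $B_r$ and is not contained in $B_{L_k}$ has length at least $L_k-r$. Such segments therefore carry in $B_r$ a mass at most $2r\|u_k\|_1/(L_k-r)$, and discarding them does not change the vague limit. The mass of the remaining segments is bounded from below, since $\mu\neq0$. By \eqref{variance} there are numbers $\bar c_k$ with
\[
\int|c(I)-\bar c_k|\,|I|\dd\nu_k^{L_k}\longrightarrow0 ,
\]
and by \eqref{centre} we can take $\bar c_k=0$ in case (ii).

Slide each remaining segment along its line until its midpoint has first coordinate $\bar c_k$. The superposition of the displaced segments still converges vaguely to $\mu$, as is seen with Lipschitz test functions. On each line it is a non-increasing function of $|x_1-\bar c_k|$. Since $\mu\ne0$, the sequence $(\bar c_k)$ is bounded. Thus $\mu$ is symmetric about a hyperplane $\{x_1=\bar c\}$ and non-increasing away from it.

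The same holds in every direction. The $d$ coordinate directions provide a centre of symmetry $z$. Every other hyperplane of symmetry contains $z$, because a finite non-zero measure on $\R$ has at most one centre of symmetry. Consequently
\[
\mu=m_0\,\delta_z+\rho(|x-z|)\dd x
\]
with $m_0\ge0$ and $\rho$ non-increasing. In case (ii), $z=0$.

\step{Step 3 - The limit equation.} Put $a=0$ in case (i) and $a=1$ in case (ii), and translate so that $z=0$. The fluxes $J[u_k]$ are bounded in $L^1_{\rm loc}$. Near any point which is not an atom of $\mu$, estimate \eqref{st1} bounds $u_k$ in $L^2$ and $u_k^m$ in $W^{1,1}$. Hence $u_k\to\rho$ there in $L^q$ for all $q<2$, in particular for $q=m$ and $q=2d/(d+1)$. We pass to the limit in $u_k\nabla\K*u_k$ by the HLS inequality for the nearby part of $u_k$ and by vague convergence for the rest. With $Q(r):=\mu(B_r)$, Newton's theorem gives
\begin{equation}\label{ode}
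-(\rho^m)'=\rho\,\Big(\frac{Q(r)}{\sigma_dr^{d-1}}+ar\Big)\qquad\text{for }r>0 .
\end{equation}
Assume that $\rho\not\equiv0$. Then $\rho$ is continuous on $(0,\infty)$ and positive near $0$. Where it is positive, $p:=\frac m{m-1}\rho^{m-1}$ solves $-p'=Q/(\sigma_dr^{d-1})+ar$.

If $m_0>0$, then $p\ge cr^{2-d}$ near $0$, that is $\rho\ge cr^{-d}$, which is not integrable. So $m_0=0$. Then $\rho$ is square integrable near $0$ and $Q(r)\le Cr^{d/2}$. A bound $Q\le Cr^\beta$ near $0$ with $0<\beta<d-2$ implies $p\le Cr^{\beta+2-d}$, whence $Q\le Cr^{\beta d/(d-2)}$. Iterating, and lowering $\beta$ slightly if it equals $d-2$, we reach some $\beta>d-2$. Thus $p$ is bounded.

If $a=0$, then up to its first zero $\rho^{m-1}$ is a regular radial solution to the equation defining $\zeta$. Such a solution is determined by its value at the origin, so that $\rho$ is a dilation of $V$. This proves (i).

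\step{Step 4 - The confined case.} If $a=1$, then $-p'\ge r$ and $\rho$ has compact support. We compare solutions to \eqref{ode} in the mass variable; see \cite{LY} for related comparisons. For a bounded compactly supported solution of mass $M'$, let $r(q)$ and $v(q)$ be the radius and the volume of the centred ball of mass $q\in(0,M']$, and let $P(q):=\rho(r(q))^m$. Then
\[
v'=P^{-1/m},\qquad P(q)=\int_q^{M'}\Big(\frac{s}{\sigma_d^2\,r(s)^{2d-2}}+\frac{a}{\sigma_d\,r(s)^{d-2}}\Big)\dd s .
\]
Consider two such solutions, with parameters $a_1=1$ and $a_2\in\{0,1\}$ and masses $M'_1\ge M'_2$. The ratio $v_1/v_2$ extends continuously to $[0,M'_2]$, with value $(P_2(0)/P_1(0))^{1/m}$ at $0$. Let $\Lambda$ be its maximum, and assume that $a_2=0$ or $\Lambda>1$. Then
\[
r_1^{2-2d}\ge\Lambda^{-m}r_2^{2-2d},\qquad r_1^{2-d}\ge\Lambda^{1-m}r_2^{2-d}>a_2\Lambda^{-m}r_2^{2-d}.
\]
Hence $P_1>\Lambda^{-m}P_2$ and $v_1'<\Lambda v_2'$ on $[0,M'_2)$. This forces $v_1/v_2<\Lambda$ on $[0,M'_2]$, a contradiction.

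Taking $V$ as the second solution, we conclude that the mass $M'$ of $\rho$ is less than $M_c$. Comparing $\rho$ and $W_{M'}$ in both orders, we then find $\rho=W_{M'}$.
\end{proof}

We set $\mu_M:=W_M$ for $M<M_c$ and $\mu_{M_c}:=M_c\,\delta_0$.

\begin{proposition}[Mass of almost stationary sequences]\label{prop:PS}
Let $(\rho_k)$ be a tight sequence in $\X$ with $\|\rho_k\|_1=M>0$. If $\|J[\rho_k]-\rho_kX_{A_k}\|_1\to0$ for some $A_k\to\infty$, then $M\le M_c$ and $\rho_k\to\mu_M$ narrowly.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:limits}~(ii), it suffices to prove that $M=M_c$ whenever $\rho_k\to M\delta_0$ narrowly. In that case $J[\rho_k]\to0$ in $L^1_{\rm loc}$.

Fix a small $\eta\le\min\{\eps_0,M/2\}$. Let $\bar B(x_k,r_k)$ be a ball of minimal radius among those carrying a mass at least $M-\eta$. Then $r_k\to0$ and $x_k\to0$. We take $x_k$ as the origin and claim that, if $\eta$ is small enough,
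\begin{equation}\label{neck}
\limsup_{k\to\infty}\int_{|y|>8r_k}\rho_k\le\frac\eta2 .
\end{equation}
We apply \eqref{virial} to the field
\[
X(y):=\big(1-\chi(|y|/(4r_k))\big)\,\chi(|y|)\,|y|^{d-2}\,y .
\]
It is supported in $\{4r_k\le|y|\le2\}$ and satisfies $|X|\le|y|^{d-1}$ and $|DX|\le C|y|^{d-2}$. The left-hand side of \eqref{virial} tends to zero. Let $\Omega:=\{3r_k\le|y|\le3\}$. Cover it by balls $B(y,|y|/4)$, $y\in\Omega$, whose doubles have bounded overlap. These doubles do not meet $B_{r_k}$, so that \eqref{st2} yields
\[
S_k:=\int_\Omega|y|^{d-2}\rho_k^m\le C\eta^{1+\alpha}+o(1).
\]
The first term on the right-hand side of \eqref{virial} is at most $CS_k$. In the double integral we distinguish three kinds of pairs $(y,y')$.
\begin{itemize}
\item If both points are in $B_{r_k}$, the kernel vanishes.
\item If only $y'$ is in $B_{r_k}$, the kernel is at least $c|X(y)||y|^{1-d}$. These pairs contribute at least $cM\int_{8r_k<|y|<1}\rho_k$.
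\item Let both points be outside $B_{r_k}$. If $|y-y'|\ge\frac14\max\{|y|,|y'|\}$, the kernel is bounded, which gives $O(\eta^2)$. Otherwise it vanishes unless $y,y'\in\Omega$, and it is bounded by $C(|y||y'|)^{(d-2)/2}|y-y'|^{2-d}$. By the HLS and H\"older inequalities this gives at most $C\||y|^{(d-2)/2}\rho_k\mathbf 1_\Omega\|_{2d/(d+2)}^2\le C\eta^{2/d}S_k$.
\end{itemize}
Hence $cM\int_{8r_k<|y|<1}\rho_k\le C\eta^{1+\alpha}+o(1)$. The mass outside $B_1$ tends to zero, and \eqref{neck} follows.

Returning to the original coordinates, consider $r_k^d\rho_k(x_k+r_k\,\cdot)$. Lemma~\ref{lem:limits}~(i) applies to a vaguely convergent sub-sequence, with $\Psi_k:=r_k^{d-2}U_{A_k}(x_k+r_k\,\cdot)$. By \eqref{neck} the mass of the limit lies in $[M-\eta/2,M]$. The limit is not a Dirac mass, for otherwise a ball of radius $r_k/2$ would carry a mass larger than $M-\eta$. Its mass is therefore $M_c$. As $\eta$ is arbitrarily small, $M=M_c$.
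\end{proof}

\subsection{Estimates near the minimisers}

This subsection is used only for $M=M_c$. Outside $B_1$ we have $\nabla\phi_V=-(\kappa/d)\,y/|y|^d$. We introduce the bounded functions
\[
\Theta_0(y):=\int_0^{|y|}\chi(r/2)\max\{r,r^{d-1}\}\dd r,\qquad \Theta_i(y):=\chi(|y|/2)\,y_i\quad(1\le i\le d).
\]
We consider $v\in\X$ such that $h:=v-V$ satisfies
\begin{equation}\label{ortho}
\int h=0,\qquad\int\Theta_j\,h=0\quad(0\le j\le d),\qquad\|h\|_1\le\delta,
\end{equation}
and we write $\eps:=\int_{|y|>2}v$, so that $\eps\le\delta$.

\begin{lemma}[Distance to $V$]\label{lem:linear}
If \eqref{ortho} holds with $\delta$ small enough, then
\[
\|h\|_1+\|h\|_2^m\le C\,\big(\eps+\|J[v]\|_1\big).
\]
\end{lemma}

\begin{proof}
Put $w:=v^m-V^m$ and $\psi:=\K*h$. Since $J[V]=0$,
\begin{equation}\label{weq}
\nabla w=h\nabla\phi_V+V\nabla\psi+h\nabla\psi-J[v].
\end{equation}
We have $\|V\nabla\psi\|_1\le C\|h\|_1$ and, by \eqref{hls2}, $\|h\nabla\psi\|_1\le C\|h\|_1^{2/d}\|h\|_2^m$. As $|h|^m\le|w|$, it follows from \eqref{sob} that, for small $\delta$,
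\begin{equation}\label{wbound}
\|h\|_2^m\le\|w\|_{d/(d-1)}\le C\|\nabla w\|_1\le C\big(\|h\|_1+\|J[v]\|_1\big).
\end{equation}
It remains to bound $\|h\|_1$. Assume for contradiction that there is a sequence with $\delta_k:=\|h_k\|_1\to0$ and $\eps_k+\|J[v_k]\|_1=o(\delta_k)$. By \eqref{wbound}, \eqref{hls2} and \eqref{holder},
\[
\|h_k\nabla\psi_k\|_1+\|h_k\|_m^m=o(\delta_k).
\]

\step{Step 1 - Compactness.} By \eqref{wbound}, a sub-sequence of $w_k/\delta_k$ converges to some $\bar w$ in $L^1_{\rm loc}$. In $B_1$ we can write $w_k=q_kh_k$, where $q_k\ge V^{m-1}$ and $q_k\to mV^{m-1}$ in measure. Hence $h_k/\delta_k\to\bar h:=\bar w/(mV^{m-1})$ in $L^1_{\rm loc}(B_1)$, and $\bar h\in L^1(B_1)$ by Fatou's lemma.

To control the rest, let $\theta>0$ be small. Let $g(r)$ be the piecewise affine function equal to $1$ on $[1-\theta,2]$ and to $0$ outside $(1-2\theta,3)$. Multiply \eqref{weq} by ${\rm sign}(w_k)\,X$, where $X:=g(|y|)\,y/|y|$, and integrate. Since $w_k$ and $h_k$ have the same sign,
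\[
\int g\,|h_k|\,|\nabla\phi_V|\le\int|w_k|\dv X+\int gV|\nabla\psi_k|+o(\delta_k).
\]
On the support of $g$ we have $V+V^{m-1}\le C\theta$, and thus $|w_k|\le C\theta|h_k|+C|h_k|^m$. Moreover $\dv X\le C+\theta^{-1}\mathbf 1_{\{1-2\theta<|y|<1-\theta\}}$. Therefore
\[
\limsup_{k\to\infty}\frac1{\delta_k}\int_{1-\theta<|y|<2}|h_k|\le C\int_{1-2\theta<|y|<1}|\bar h|+C\theta .
\]
The right-hand side tends to zero with $\theta$, and $\eps_k=o(\delta_k)$. Extending $\bar h$ by zero, we conclude that $h_k/\delta_k\to\bar h$ in $L^1(\R^d)$. In particular $\|\bar h\|_1=1$ and $\int\Theta_j\bar h=0$ for all $j$.

\step{Step 2 - Non-degeneracy.} The argument is classical; compare \cite{CLLS}. Let $\bar\psi:=\K*\bar h$. The limit of \eqref{weq} in $B_1$ is $\nabla\bar w=\bar h\nabla\phi_V+V\nabla\bar\psi$, which can be written $\nabla(\bar w/V)=\nabla\bar\psi$. Thus, for some constant $c$,
\[
-\Delta(\bar\psi+c)=\bar h=q\,(\bar\psi+c)\quad\text{in }\R^d,\qquad q:=V^{2-m}/m .
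\]
The function $q$ is H\"older continuous and supported in $\bar B_1$. By elliptic regularity $\bar\psi$ is $C^2$, and it is smooth in $B_1$. We expand $\bar\psi+c$ in spherical harmonics.

The radial component is determined by its value at the origin. It is thus a multiple of the solution $(d-2)(\phi_V-c_dM_c)+y\cdot\nabla\phi_V$, which does not vanish there.

A component $\psi_l(r)$ of degree $l\ge1$ is $O(r^l)$ near $0$ and is a multiple of $r^{2-d-l}$ for $r>1$. The positive function $\gamma:=-\phi_V'$ solves the equation of degree one, so that $\varphi:=\psi_l/\gamma$ satisfies
\[
\varphi''+\Big(\frac{d-1}r+\frac{2\gamma'}\gamma\Big)\varphi'=\frac{l(l+d-2)-(d-1)}{r^2}\,\varphi .
\]
If $l=1$, then $\varphi$ is constant for $r>1$, hence everywhere. If $l\ge2$, then $\varphi$ tends to zero at $0$ and at infinity, and it vanishes by the maximum principle.

It follows that $\bar h$ is a linear combination of $\dv(yV)$ and the $\partial_iV$. Now $\int\Theta_0\dv(yV)=-M_2[V]$ and $\int\Theta_i\,\partial_jV=-M_c\delta_{ij}$, while the mixed integrals vanish by parity. Hence $\bar h=0$, a contradiction.
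\end{proof}

\begin{proposition}[Expansions near $V$]\label{prop:near}
Assume \eqref{ortho} with $\delta$ small enough, and put
\[
E:=\D[v]+\D[v]^{(1+\alpha)/2},\qquad\E:=\delta^\alpha\eps+E .
\]
Then, for all $R\ge2$ and $1\le i\le d$,
\begin{gather}
\int_{2<|y|<R}v\le CR^{2d-2}\,\E,\qquad \F[v]\le C(\eps+E),\label{near1}\\
\Big|\int\nabla\Theta_0\cdot J[v]-\frac\kappa d\,\eps\Big|\le C\E,\qquad\Big|\int\nabla\Theta_i\cdot J[v]\Big|\le C\Big(\frac\eps R+R\,\E\Big).\label{near2}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{holder} and Lemma~\ref{lem:linear},
\[
\|h\|_m^m\le C\big(\eps+\D[v]^{1/2}\big)^{1+\alpha}\le C\E .
\]
Since $1<m<2$, we have $0\le v^m-V^m-mV^{m-1}h\le C|h|^m$. We expand \eqref{virial} around $V$ and bound the quadratic term by \eqref{vhls}. For a bounded Lipschitz field $X$ this gives
\begin{equation}\label{expand}
\begin{gathered}
\Big|\int X\cdot J[v]-\int h\,\mathcal LX\Big|\le C\|DX\|_\infty\,\E,\\
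\mathcal LX:=mV^{m-1}\dv X+X\cdot\nabla\phi_V-\K*\dv(VX).
\end{gathered}
\end{equation}

Let $g(y):=\min\{(|y|-1)_+,1\}$ and $\mathcal A:=\int g\,|y|^{2-2d}v$. For $X=g\,y/|y|^d$ we have $VX=0$ and $\int h\,\mathcal LX=-(\kappa/d)\mathcal A$, while $|\int X\cdot J[v]|\le(\mathcal A\,\D[v])^{1/2}$. Hence $\mathcal A\le C\E$, which contains the first inequality of \eqref{near1}. Next, (F1) and $\int h=0$ give
\[
\F[v]=\frac1{m-1}\int\big(v^m-V^m-mV^{m-1}h\big)+\int(c_dM_c-\phi_V)_+\,v-\frac{c_d}2\,\W(h).
\]
As $(c_dM_c-\phi_V)_+\le Cg$, the right-hand side is at most $C(\E+\mathcal A+\eps)$. This proves the second inequality.

For $X=\nabla\Theta_0$ we have $VX=Vy$, and
\[
\K*\dv(Vy)=(d-2)\phi_V+y\cdot\nabla\phi_V
\]
vanishes outside $B_1$. Inside $B_1$, (F1) gives $\mathcal LX=dmV^{m-1}-(d-2)\phi_V=-\kappa/d$. Thus $\mathcal LX=-(\kappa/d)\chi(|y|/2)$ in the whole space. Using $\int h=0$ again,
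\[
\int h\,\mathcal LX=\frac\kappa d\int\big(1-\chi(|y|/2)\big)v=\frac\kappa d\,\eps+O(\mathcal A).
\]
Finally, for $X=\nabla\Theta_i$ the function $\mathcal LX=(X-e_i)\cdot\nabla\phi_V$ vanishes in $B_2$ and is $O(|y|^{1-d})$. Hence $|\int h\,\mathcal LX|\le C(\eps\mathcal A)^{1/2}\le C(\eps/R+R\mathcal A)$. Together with \eqref{expand}, this proves \eqref{near2}.
\end{proof}

\section{Critical threshold}\label{sec:threshold}

\subsection{Finite time blow-up in the super-critical case}

We study an arbitrary global solution and show that its mass is at most $M_c$.

\begin{lemma}[Decay of global solutions]\label{lem:decay}
If $T_\omega=\infty$, then for all $t>0$
\[
0\le\F[u(t)]\le C\,t^{-(d-2)/d},\qquad\int_0^t\|J[u(t')]\|_1\dd t'\le C\,t^{1/d},
\]
where $C$ depends only on $d$ and $M$.
\end{lemma}

\begin{proof}
By \eqref{energy} and Proposition~\ref{prop:loj},
\[
\frac{\rm d}{{\rm d}t}\F[u]\le-\frac{\|J[u]\|_1^2}M\le-c\,|\F[u]|^{(2d-2)/(d-2)} .
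\]
The exponent is larger than one. A negative value of $\F[u]$ would thus lead to $-\infty$ in finite time, which is impossible. Integration then gives the upper bound. Finally, $\int_t^{2t}\|J[u]\|_1\le(Mt\,\F[u(t)])^{1/2}\le Ct^{1/d}$, and we sum over dyadic intervals.
\end{proof}

We pass to self-similar variables by setting
\[
\rho(s,y):=(1+dt)\,u(t,\ee^sy),\qquad\ee^s=(1+dt)^{1/d}.
\]
Then $\partial_s\rho+\dv(J[\rho]-y\rho)=0$. The function $F(s):=\F[\rho(s)]=\ee^{(d-2)s}\F[u(t)]$ satisfies
\begin{equation}\label{Fprime}
F'=(d-2)F-\D[\rho].
\end{equation}

\begin{proposition}[Global solutions]\label{prop:global}
If $T_\omega=\infty$, then $M\le M_c$, the function $F$ is bounded, and $\rho(s)\to\mu_M$ narrowly as $s\to\infty$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $u_0$.

\step{Step 1 - Tightness.} By Lemma~\ref{lem:decay} and \eqref{Fprime},
\begin{equation}\label{apriori}
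0\le F(s)\le C,\qquad\int_s^{s+1}\|J[\rho]\|_1^2\le M\int_s^{s+1}\D[\rho]\le C .
\end{equation}
In particular $s\mapsto\int\psi\,\rho(s)$ is uniformly continuous for each $\psi\in C_c^1(\R^d)$. Testing \eqref{pks} with $\min\{(|x|/(A\ee^s)-1)_+,1\}$ and using Lemma~\ref{lem:decay} again, we get
\[
\int_{|y|>2A}\rho(s)\le\int_{|x|>A}u_0+\frac CA .
\]
So the family $(\rho(s))_{s\ge0}$ is tight. For large $A$ we apply Lemma~\ref{lem:virial} with $G=\{|y|\ge A/2\}$, $r=1$ and $R=A/2$. It provides numbers $\eta_A$, independent of $s$ and decreasing to zero as $A\to\infty$, such that
\begin{equation}\label{RA}
\mathcal R_A(s):=(d-2)F(s)-\int X_A\cdot J[\rho(s)]\quad\text{satisfies}\quad\int_s^{s+1}|\mathcal R_A|\le\eta_A .
\end{equation}
The same bound holds when $A$ varies with time, as long as it stays above the value appearing on the right-hand side.

\step{Step 2 - A substitute for the second moment.} Define
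\[
N(s):=(d-2)\int_0^s\ee^{-2(s-s')}F(s')\dd s',\qquad\G:=F+N .
\]
Both functions are bounded, and $N'=(d-2)F-2N$. Fix $s$ and test \eqref{pks} with the time-independent function $U_A(\ee^{-s}x)$. Since $U_A(y/\theta)=\theta^{-2}U_{A\theta}(y)$, the result is
\[
\int U_A\,\rho(s)=\int U_A(\ee^{-s}x)\,u_0(x)\dd x+N(s)-\int_0^s\ee^{-2(s-s')}\,\mathcal R_{A\ee^{s-s'}}(s')\dd s' .
\]
The first term on the right tends to zero as $s\to\infty$, by dominated convergence. Thus
\begin{equation}\label{Nclose}
\limsup_{s\to\infty}\Big|\int U_A\,\rho(s)-N(s)\Big|\le C\eta_A .
\end{equation}
Let $\D_A:=\int|J[\rho]-\rho X_A|^2/\rho$. We expand the square and use $|X_A|^2\le2U_A$ together with $\G'=2(d-2)F-\D[\rho]-2N$. This gives
\[
\G'+\D_A\le2\,\mathcal R_A+2\Big(\int U_A\,\rho-N\Big).
\]
By \eqref{RA} and \eqref{Nclose}, for every large $A$,
\begin{equation}\label{lyap}
\limsup_{s\to\infty}\ \sup_{0\le a\le b\le1}\Big[\G(s+b)-\G(s+a)+\int_{s+a}^{s+b}\D_A\Big]\le C\eta_A .
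\end{equation}

\step{Step 3 - The bound on the mass.} We call a sequence $s_k\to\infty$ {\it flat} if
\[
\liminf_{k\to\infty}\big[\G(s_k+1)-\G(s_k)\big]\ge0 .
\]
This is the case if $\G(s_k)\to\liminf\G$, and also if $\G(s_k+1)\to\limsup\G$. In particular flat sequences exist.

Let $(s_k)$ be flat. By \eqref{lyap} and a diagonal argument, there are $A_k\to\infty$ with $\int_{s_k}^{s_k+1}\D_{A_k}\to0$. Every sub-sequence then has a further sub-sequence along which $\D_{A_k}(s_k+a)\to0$ for a.e.\ $a\in(0,1)$. As $\|J[\rho]-\rho X_A\|_1^2\le M\D_A$, Proposition~\ref{prop:PS} shows that $M\le M_c$ and that $\rho(s_k+a)\to\mu_M$ for these $a$. By the uniform continuity in Step~1,
\begin{equation}\label{flatconv}
\rho(s_k+a)\longrightarrow\mu_M\quad\text{narrowly, for all }a\in[0,1].
\end{equation}

\step{Step 4 - Convergence.} Let $(s_k)$ be flat. By \eqref{Nclose} and \eqref{flatconv}, $N(s_k+a)\to M_2[\mu_M]/2$ for all $a\in[0,1]$. The equation for $N$ then gives
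\[
(d-2)\int_{s_k+a}^{s_k+b}F\longrightarrow(b-a)\,M_2[\mu_M]\qquad\text{for }0\le a\le b\le1 .
\]
Since $\ee^{-(d-2)s}F(s)$ is non-increasing, $F(s_k+1/2)\to M_2[\mu_M]/(d-2)$. So $\G(s_k+1/2)$ has a limit $\G_\infty$ which depends only on $M$ and $d$. Letting $A\to\infty$ in \eqref{lyap} and using flatness, we obtain
\[
\G(s_k)\ge\G(s_k+1/2)-o(1)\ge\G(s_k+1)-o(1)\ge\G(s_k)-o(1).
\]
Thus $\G(s_k)$ and $\G(s_k+1)$ both tend to $\G_\infty$. The two examples of flat sequences in Step~3 show that $\liminf\G=\limsup\G$. Hence every sequence $s_k\to\infty$ is flat, and \eqref{flatconv} completes the proof.
\end{proof}

Proposition~\ref{prop:global} and Corollary~\ref{cor:crit} prove Theorem~\ref{main} in the super-critical case.

\subsection{Global existence in the critical case}

From here to the end of the section, $M=M_c$. Thus $0\le\F[u(t)]\le\F[u_0]$ by \eqref{coer}.

Suppose that the ratio $\F[u(t)]/\|u(t)\|_m^m$ is small. By (F2), $u(t)$ is close to $V$ in $L^1\cap L^m$ after a dilation and a translation. The map
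\[
(\lambda,z)\longmapsto\Big(\int\Theta_j\Big(\frac{x-z}\lambda\Big)V(x)\dd x\Big)_{0\le j\le d}
\]
has the invertible differential $-{\rm diag}(M_2[V],M_c,\dots,M_c)$ at $(1,0)$. By the implicit function theorem there are unique parameters $\lambda(t)>0$ and $z(t)\in\R^d$ such that
\[
v(t,y):=\lambda(t)^d\,u\big(t,z(t)+\lambda(t)y\big)
\]
is close to $V$ and $h:=v-V$ is orthogonal to all the $\Theta_j$. The quantity
\[
\delta(t):=\|h(t)\|_1+\|h(t)\|_m+\F[v(t)]
\]
tends to zero with the ratio. The parameters are locally absolutely continuous, because $\Theta_j\in C^{1,1}$ and $\|J[u]\|_1$ is locally integrable in time.

Let $\eps$, $E$ and $\E$ be the quantities of Proposition~\ref{prop:near} associated with $v(t)$ and $\delta(t)$. We define $\tau$ and $\Sigma$, up to additive constants, by
\[
{\rm d}\tau:=\frac{{\rm d}t}{\lambda^d},\qquad{\rm d}\Sigma:=\frac{\kappa\,\eps}{M_2[V]}\dd\tau .
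\]
A prime now denotes the derivative with respect to $\tau$.

\begin{lemma}[Law of the core]\label{lem:core}
Assume that the ratio above is small enough on $[t_1,t_2]$. Then, for all $R\ge2$,
\begin{equation}\label{mod}
\big|(\log\lambda^d)'-\Sigma'\big|\le C\E,\qquad\frac{|z'|}\lambda\le C\Big(\frac\eps R+R\,\E\Big).
\end{equation}
Moreover, with $\bar\delta:=\max_{[t_1,t_2]}\delta$ and $\Sigma_{12}:=\Sigma(t_2)-\Sigma(t_1)$,
\begin{equation}\label{core}
\int_{t_1}^{t_2}\E\dd\tau+\Big|\log\frac{\lambda(t_2)^d}{\lambda(t_1)^d}-\Sigma_{12}\Big|\le C\,\bar\delta^{\,\alpha}\,(1+\Sigma_{12}).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the orthogonality conditions, we get
\[
\frac{\lambda'}\lambda\int y\cdot\nabla\Theta_j\,v+\frac{z'}\lambda\cdot\int\nabla\Theta_j\,v=\int\nabla\Theta_j\cdot J[v],\qquad0\le j\le d .
\]
The matrix of this system is ${\rm diag}(M_2[V],M_c,\dots,M_c)+O(\delta)$. By \eqref{near2} we first obtain $(|\lambda'|+|z'|)/\lambda\le C(\eps+E)$, and then \eqref{mod}.

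Let $H:=\F[v]=\lambda^{d-2}\F[u]$, so that $H\le\delta\le1$ and
\[
H'=-\D[v]+(d-2)\frac{\lambda'}\lambda\,H .
\]
While $H>0$, Young's inequality gives $\D[v]^{(1+\alpha)/2}\le\D[v]H^{\alpha-1}+H^{1+\alpha}$. Using \eqref{near1}, we deduce
\[
E\le2\,\D[v]\,H^{\alpha-1}+H^{1+\alpha}\le-\frac2\alpha\,(H^\alpha)'+C\delta^\alpha(\eps+E).
\]
If $H$ vanishes at some time, then $\D[v]=0$ and $E=0$ afterwards. For small $\delta$ the last occurrence of $E$ is absorbed, and integration gives the bound on $\int\E\dd\tau$. The rest of \eqref{core} follows from \eqref{mod}.
\end{proof}

\begin{proposition}[Global existence in the critical case]
If $M=M_c$, then $\|u(t)\|_m$ is bounded and $T_\omega=\infty$.
\end{proposition}

\begin{proof}
Otherwise, for every large $K$ there are $t_1<t_2$ such that $\|u(t_1)\|_m^m=K$, $\|u(t_2)\|_m^m=K^2$, and $\|u\|_m^m\ge K$ on $[t_1,t_2]$. On this interval the ratio is at most $\F[u_0]/K$, so that \eqref{core} yields $\lambda(t_2)\ge\lambda(t_1)/2$. But $\|u\|_m^m=\lambda^{2-d}\|v\|_m^m$, and $\|v\|_m$ is close to $\|V\|_m$. Hence $K^2\le CK$, which is false for large $K$. Corollary~\ref{cor:crit} gives $T_\omega=\infty$.
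\end{proof}

\subsection{Does it converge or does it spread?}

By Lemma~\ref{lem:core}, the growth of $\lambda^d$ is governed by the time that the mass spends outside the core. We now compute this time. Let
\[
\T(L,T):=\int_0^T\!\!\int_{|x|>L}u\dd x\dd t .
\]

\begin{lemma}[Law of the tail]\label{lem:tail}
For $\theta\in(0,1/2)$ there is $\eta>0$ with the following property. Assume that $L^d\le\eta T$ and that $\int_{|x|>\eta L}u(t)\le\eta$ for all $t\in[0,T]$. Put $\varpi:=\sup_{t\le T}\int_{|x|>L}u(t)$. Then
\begin{align}
\kappa\,\T(2L,T)&\le(1+3\theta)\,\I(T)+\theta\,\T(L,T)+\varpi L^d,\label{tail1}\\
(1-2\theta)\,\I(T)&\le(\kappa+\theta)\,\T(L,T)+\varpi L^d+\int\min\{|x|^d,2L^d\}\,u_0\dd x .\label{tail2}
\end{align}
\end{lemma}

\begin{proof}
We write $\xi:=|x|^d$, and we denote by $\delta$ various quantities which tend to zero with $\eta$.

\step{Step 1 - Approximate transport.} Let $r:=\min\{t^{1/d},|x|/2\}$. Lemma~\ref{lem:parab} gives $u(t,x)\le\delta r^{-d}$ for $|x|\ge L/2$ and $0<t\le T$. For $|x|\ge L$ we split $\nabla\K*u(t,x)$ into the contributions of $B_{\eta L}$, of $B(x,r)$, and of the rest, whose mass is at most $\eta$. This gives
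\[
\Big|\nabla\K*u+\frac\kappa d\,\frac x{|x|^d}\Big|\le\delta\,r^{1-d}.
\]
Let $g(t,\xi)$ be smooth, with $\partial_\xi g$ supported in a bounded subset of $\{\xi\ge L^d\}$. We test \eqref{pks} with $g(t,|x|^d)$ and write $u^m=u^{m-1}u$ in the diffusion term. The two pointwise bounds yield
\begin{equation}\label{transport}
\Big|\frac{\rm d}{{\rm d}t}\int g\,u-\int(\partial_tg-\kappa\,\partial_\xi g)\,u\Big|\le\delta\int\big(|\partial_\xi g|+\xi\,|\partial_\xi^2g|\big)\max\Big\{1,\frac\xi t\Big\}^{(d-1)/d}u .
\end{equation}

\step{Step 2 - Control of the error.} The quantity
\[
\mathcal S:=\int_0^T\!\!\int_{|x|>L}w\,u\dd x\dd t,\qquad w:=\max\Big\{1,\frac{\min\{\xi,T\}}t\Big\}^{(d-1)/d},
\]
is finite. We claim that
\begin{equation}\label{Sbound}
\mathcal S\le C\,\big(\T(L,T)+\I(T)+\varpi L^d\big).
\end{equation}
For $j\ge0$ let $\xi_j:=2^jL^d$, $T_j:=\min\{\xi_j,T\}$ and $n_j:=\sup_{t\le T}\int_{\xi_j<\xi<\xi_{j+1}}u(t)$. On the $j$-th shell we have $w\le2$ for $t\ge T_j$, and $\int_0^{T_j}w\dd t\le CT_j$. Hence
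\[
\mathcal S\le2\,\T(L,T)+C\sum_{j\ge0}T_jn_j,\qquad T_0n_0\le\varpi L^d .
\]
For $j\ge1$, apply \eqref{transport} to a cut-off function $g(\xi)$ which equals $1$ on $[\xi_j,\xi_{j+1}]$, is supported in $[\xi_{j-1},\xi_{j+2}]$, and satisfies $|\partial_\xi g|+\xi|\partial_\xi^2g|\le C/\xi_j$. On its support, $(T_j/\xi_j)\max\{1,\xi/t\}^{(d-1)/d}\le Cw$. Therefore
\[
T_jn_j\le C\int_{\xi_{j-1}<\xi<\xi_{j+2}}\Big(\min\{\xi,T\}\,u_0+\int_0^T(1+\delta w)\,u\dd t\Big)\dd x .
\]
We sum over $j$ and absorb the term $C\delta\mathcal S$ to obtain \eqref{Sbound}.

\step{Step 3 - The dual equation.} Let $\beta(\xi):=1-\chi(\xi/L^d)$. Given a smooth non-increasing function $\gamma$ with values in $[0,1]$ and vanishing on $[2,\infty)$, set
\[
g(t,\xi):=\int_0^\xi\beta(s)\,\gamma\Big(\frac{s+\kappa t}{\kappa T}\Big)\dd s,\quad\text{so that}\quad\partial_tg-\kappa\,\partial_\xi g=-\kappa\int_0^\xi\frac{{\rm d}\beta}{{\rm d}s}(s)\,\gamma\Big(\frac{s+\kappa t}{\kappa T}\Big)\dd s .
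\]
The integral over $(0,T)$ of the right-hand side of \eqref{transport} is at most $C_\gamma\delta\mathcal S$.

First take $\gamma=1$ on $(-\infty,1+\theta]$ and $\gamma=0$ on $[1+2\theta,\infty)$. If $2\eta\le\theta\kappa$, then $\partial_tg-\kappa\partial_\xi g=-\kappa\beta$ for $t\le T$. Also $g(T,\cdot)\ge0$ and $g(0,\xi)\le(1+2\theta)\min\{\xi,\kappa T\}$. Thus
\[
\kappa\,\T(2L,T)\le(1+2\theta)\,\I(T)+C_\gamma\delta\mathcal S .
\]
Next take $\gamma=1$ on $(-\infty,1-\theta]$ and $\gamma=0$ on $[1,\infty)$. Then $\partial_tg-\kappa\partial_\xi g\ge-\kappa\beta$ and $g(T,\cdot)=0$, while $g(0,\xi)\ge(1-\theta)\min\{\xi,\kappa T\}-\min\{\xi,2L^d\}$. Thus
\[
(1-\theta)\,\I(T)\le\kappa\,\T(L,T)+\int\min\{\xi,2L^d\}\,u_0+C_\gamma\delta\mathcal S .
\]
For small $\eta$, these two inequalities and \eqref{Sbound} give \eqref{tail1} and \eqref{tail2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in the critical case]
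By Proposition~\ref{prop:global}, $\F[\rho(s)]$ is bounded and $\rho(s)\to M_c\delta_0$, so that $\|\rho(s)\|_m\to\infty$. The scale-invariant ratio $\F[u]/\|u\|_m^m$ therefore tends to zero. Hence $\lambda$ and $z$ are defined on some interval $[t_*,\infty)$, and
\[
\delta(t)\longrightarrow0,\qquad\lambda(t)^d=o(t).
\]
We take $t_*$ so large that $C\bar\delta^{\,\alpha}\le1/2$ in \eqref{core}. We shall show that $\I$ is bounded if $\Sigma$ is bounded and that $\I$ is unbounded otherwise. Since $\sup\I=\int|x|^du_0$, these two cases are exactly (a) and (b).

\step{Case 1 - $\Sigma$ is bounded.} By \eqref{core}, $\int^\infty(\eps+\E)\dd\tau<\infty$. By \eqref{mod}, $\lambda(t)\to\lambda_\infty\in(0,\infty)$ and $z(t)\to z_\infty\in\R^d$. It follows that $\int^\infty(\eps+\E)\dd t<\infty$ and that $u(t)\to\lambda_\infty^{-d}V((\cdot-z_\infty)/\lambda_\infty)$ in $L^1$. The convergence is uniform by Corollary~\ref{cor:crit}.

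Let $\eta$ correspond to $\theta=1/4$ in Lemma~\ref{lem:tail}. Fix $L$ so large that $\int_{|x|>\eta L}u(t)\le\eta$ for all $t\ge0$ and $B(z(t),2\lambda(t))\subset B_L$ for all $t\ge t_*$. Then $\T(L,T)\le M_ct_*+\int_{t_*}^\infty\eps\dd t$ for all $T$, and \eqref{tail2} shows that $\I$ is bounded.

In particular $M_2[u_0]<\infty$. Testing \eqref{pks} with $U_A$ and letting $A\to\infty$ in \eqref{virial}, we find
\[
M_2[u(t)]=M_2[u_0]+2(d-2)\int_0^t\F[u].
\]
This is bounded, by the second inequality of \eqref{near1}. The centre of mass is conserved since $\int J[u]=0$, and the bound on the second moment lets us pass to the limit in it. Hence $z_\infty=\bar x$.

\step{Case 2 - $\Sigma$ is unbounded.} By \eqref{core}, $\lambda(t)\to\infty$ and
\begin{equation}\label{geom}
\lambda(t)^d\le C\,\ee^{-(\Sigma(T)-\Sigma(t))/2}\,\lambda(T)^d\qquad\text{for }t_*\le t\le T .
\end{equation}
Given a large $T$, define times $t_j$ by $\Sigma(t_j)=\Sigma(T)-j$ for $j=0,1,\dots$, as long as this is possible. They divide $[t_*,T]$ into intervals on each of which $\int\E\dd\tau\le C$. For fixed $j$ and $T\to\infty$ we have $t_j\to\infty$, so that \eqref{core} gives
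\[
\int_{t_j}^T\E\dd\tau\longrightarrow0,\qquad\lambda(t)^d=(1+o(1))\,\ee^{-(\Sigma(T)-\Sigma(t))}\,\lambda(T)^d\quad\text{uniformly on }[t_j,T].
\]
We sum over the intervals, using \eqref{geom} to dominate the sums. This yields
\begin{equation}\label{sums}
\kappa\int_{t_*}^T\eps\dd t=M_2[V]\int_{t_*}^T\lambda^d\dd\Sigma\sim M_2[V]\,\lambda(T)^d,\qquad\int_{t_*}^T\E\dd t=o\big(\lambda(T)^d\big).
\end{equation}
In the same way \eqref{mod} gives $\int_{t_*}^T|z'|\dd\tau\le C\lambda(T)/R+o(\lambda(T))$ for each $R\ge2$. Hence
\[
\sup_{t_*\le t\le T}|z(t)|=o(\lambda(T)).
\]

Fix $\theta\in(0,1/2)$ and let $\eta$ be given by Lemma~\ref{lem:tail}. Put $L:=K\lambda(T)$, where the constant $K$ is so large that $B(z(t),2\lambda(t))\subset B_{\eta L}$ for $t_*\le t\le T$ when $T$ is large. We have $\eps(t)\to0$, and $u$ is tight on bounded time intervals. Therefore $\sup_{t\le T}\int_{|x|>\eta L}u(t)\to0$ as $T\to\infty$. Also $L^d=o(T)$. So Lemma~\ref{lem:tail} applies for large $T$, and
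\[
\varpi L^d+\int\min\{|x|^d,2L^d\}\,u_0=o\big(\lambda(T)^d\big).
\]

On the one hand, $\T(L,T)\le M_ct_*+\int_{t_*}^T\eps\dd t$. On the other hand, for fixed $j$ and $t\in[t_j,T]$, the ball $B_{2L}$ lies in $B(z(t),R\lambda(t))$ for some $R=R(j,K)$. By \eqref{near1} and \eqref{sums},
\[
\kappa\,\T(2L,T)\ge\kappa\int_{t_j}^T\big(\eps-CR^{2d-2}\E\big)\dd t=\big(1-\ee^{-j}+o(1)\big)\,M_2[V]\,\lambda(T)^d .
\]
As $j$ is arbitrary, $\kappa\T(L,T)$ and $\kappa\T(2L,T)$ are both equivalent to $M_2[V]\lambda(T)^d$. We insert this in \eqref{tail1} and \eqref{tail2}, and let first $T\to\infty$ and then $\theta\to0$. The result is
\[
\I(T)\sim M_2[V]\,\lambda(T)^d .
\]
In particular $\I$ is unbounded and $\lambda\sim\ell$. Since $z=o(\lambda)$, we obtain $\ell^du(t,\ell\,\cdot)\to V$ in $L^1$.

Finally, $\I$ is concave and non-decreasing, and $\lambda(t)^d=o(t)$. Hence $\lambda(t')\sim\lambda(t)$ uniformly for $t'\in[t-\lambda(t)^d,t]$. Corollary~\ref{cor:crit} then shows that the convergence is uniform.
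\end{proof}

\section{Sub-critical self-similar behaviour}\label{sec:sub}

\begin{proof}[Proof of Theorem~\ref{main} in the sub-critical case]
Let $M<M_c$. By \eqref{coer} and \eqref{energy}, $\|u(t)\|_m$ is bounded, so that $T_\omega=\infty$ by Corollary~\ref{cor:crit}. Lemma~\ref{lem:decay} and \eqref{coer} now give
\[
\|u(t)\|_m^m\le C(d,M)\,t^{-(d-2)/d}\qquad\text{for all }t>0 .
\]
We apply Corollary~\ref{cor:crit} with $\lambda^d=t/2$. It shows that $\|u(t)\|_\infty\le C(d,M)/t$, and that the functions $\rho(s)$, $s\ge1$, are uniformly bounded and uniformly equicontinuous on $\R^d$. They converge narrowly to $W_M$ by Proposition~\ref{prop:global}. They therefore converge in $L^1(\R^d)\cap L^\infty(\R^d)$.
\end{proof}

\end{document}
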